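# A direct proof of the period formula for the Ikeda–Miyawaki lift

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ibukiyama, Katsurada and Kojima proved Ikeda's conjectural formula for the period of the Ikeda–Miyawaki lift up to a factor in the Hecke field, and verified it by computer in two cases. We obtain both results from one argument, based on Poisson summation and Petersson's formula. It gives the exact formula in all cases.

## 1. Introduction

Fix positive integers $k>n$ with $k+n$ odd, and put
$$M=2n+1,\qquad N=2n+2,\qquad \kappa=k+n+1.$$
Let $h\in S^+_{k+1/2}(\Gamma_0(4))$ be a Hecke eigenform, $f\in S_{2k}(\mathrm{SL}_2(\mathbb Z))$ the corresponding primitive form, and $F=I_N(h)\in S_\kappa(\mathrm{Sp}_N(\mathbb Z))$ the Duke–Imamoğlu–Ikeda lift [Ik1]. The Ikeda–Miyawaki lift of a primitive form $g\in S_\kappa(\mathrm{SL}_2(\mathbb Z))$ is the cusp form
$$\mathcal F_{h,g}(Z)=\langle F(\mathrm{diag}(Z,\cdot)),g\rangle$$
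of degree $M$. When it is nonzero, put
$$C_{h,g}=\frac{\langle g,g\rangle\langle h,h\rangle}{\langle\mathcal F_{h,g},\mathcal F_{h,g}\rangle}\Lambda(k+n,\mathrm{St}(g)\otimes f)\prod_{i=1}^n\tilde\xi(2i)\prod_{i=1}^{n-1}\tilde\Lambda(2i+1,f,\mathrm{St}).$$

Ibukiyama, Katsurada and Kojima [IKK] deduced that $C_{h,g}\in\mathbb Q(f)\mathbb Q(g)$ from algebraicity theorems for standard, triple product and Hecke $L$-values. For $(k,n)=(10,1)$ and $(14,1)$ they found $C_{h,g}=2^{14}$ and $2^{18}$ by computing these values separately. The main step there is a machine computation with a differentiated Eisenstein series of degree six. Both results are contained in the following statement, conjectured by Ikeda [Ik2].

**Theorem 1.1.** *The lift $\mathcal F_{h,g}$ is nonzero, and $C_{h,g}=2^{(2n-1)k+4n}$.*

We compute the period directly. Poisson summation turns the norm of the restricted first Fourier–Jacobi coefficient of $F$ into a sum over $\mathbb Q$. The transformation of $f$ under $z\mapsto-1/z$ turns this into a sum of Kloosterman sums, which Petersson's formula evaluates.

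No algebraicity theorem, pullback formula, differential operator or machine computation is needed. If one wants only algebraicity and grants the algebraicity theorems, the deduction in [IKK, §3] is shorter in print. It requires a critical point $l$ with $n<l\le k-n$, which we do not.

The case $n=0$ is due to Ichino [Ic]. The closest other work is Ito's [It], which rewrites the conjecture in terms of local integrals and evaluates them; (5.4) below is an elementary counterpart of that evaluation. For earlier work on non-vanishing see [At, KY]. Our treatment of $\theta\bar\theta$ follows an idea of Nelson [Ne]. Proposition 3.2 uses the Rankin convolution of Kohnen–Skoruppa [KS] and is modelled on the formulas of Lapid–Mao [LM]. The parameter $s$ in Section 5 was suggested by the integrals of [GRS].

Section 2 lists the results we quote. Section 3 expresses the period as a sum over $\mathbb Q$, Section 4 proves a local identity, and Section 5 evaluates the sum. Section 6 returns to the examples.

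**Notation.** Let $\mathbf e(x)=e^{2\pi ix}$, and let $\psi=\prod\psi_v$ be the character of $\mathbb A/\mathbb Q$ with $\psi_\infty=\mathbf e$. Additive measures are self-dual, and $\hat A(d)=\int A(c)\psi(-cd)\,dc$. The Weil constant is defined by $\int\psi_v(cx^2)\,dx=\alpha_v(c)|2c|_v^{-1/2}$. The quotient $[G]=G(\mathbb Q)\backslash G(\mathbb A)$ has volume $1$, and $(\ ,\ )=\prod(\ ,\ )_v$ is its inner product. Modular forms are identified with their adelic lifts.

## 2. $L$-values and Ikeda lifts

Petersson products $\langle\ ,\ \rangle$ of level one are integrals over $\mathrm{Sp}_m(\mathbb Z)\backslash\mathbb H_m$, whose volume is $2\prod_{j\le m}\pi^{-j}\Gamma(j)\zeta(2j)$. The norm $\langle h,h\rangle$ includes the factor $1/6$. The $L$-functions are normalized as in [IKK]. With $\Gamma_{\mathbb C}(s)=2(2\pi)^{-s}\Gamma(s)$, put
$$\tilde\xi(s)=\Gamma_{\mathbb C}(s)\zeta(s),\qquad \Lambda(s,f)=\Gamma_{\mathbb C}(s)L(s,f),$$
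$$\tilde\Lambda(s,f,\mathrm{St})=\Gamma_{\mathbb C}(s)\Gamma_{\mathbb C}(s+2k-1)L(s,f,\mathrm{St}),$$
$$\Lambda(s,\mathrm{St}(g)\otimes f)=\Gamma_{\mathbb C}(s)\Gamma_{\mathbb C}(s-2k+\kappa)\Gamma_{\mathbb C}(s+\kappa-1)L(s,\mathrm{St}(g)\otimes f).$$
The last function has centre $s=k$. Write $\lambda_f,\lambda_g$ for the unitarily normalized Hecke eigenvalues. Let $\tau$ be the representation of $\mathrm{PGL}_2(\mathbb A)$ generated by $f$. Then $\tau_p=\mu_p\times\mu_p^{-1}$, with $\mu_p$ unitary by Deligne.

Let $V_m$ be the standard symplectic space of row vectors, with form $\{\ ,\ \}$, and let $U_m$ be the span of its last $m$ basis vectors. Write $V_m=\langle e',e\rangle\perp V_{m-1}$ with $e\in U_m$ and $\{e',e\}=1$. For $w\in V_m$ and $u\in V_{m-1}$ define
$$\mathbf t_w(c):x\mapsto x+c\{x,w\}w,\qquad \mathbf n=\mathbf t_e,\qquad \mathbf v(u):x\mapsto x+\{x,e\}u+\{x,u\}e.$$
Let $\mathcal J$ be the stabilizer of $e$, and $\omega_d$ its Weil representation with $\mathbf n(x)\mapsto\psi(dx)$. For $u\in U_{m-1}$, the elements $\mathbf v(u)$ and $\mathbf t_u(c)$ act in the Schrödinger model by $\psi(2dQ)$ and $\psi(dcQ^2)$, where $Q$ is the linear form defined by $u$. Put $\omega=\omega_1$.

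We use four known results.

**(A)** If $\mathcal F_{h,g}\ne0$, it is an eigenform with standard $L$-function $L(s,g,\mathrm{St})\prod_{i=1}^{2n}L(s+k+n-i,f)$ [Ik2]. The numbers $\lambda_g(p^2)$ determine $g$ [Ra]. Hence lifts of distinct $g$ are orthogonal.

**(B)** By Katsurada–Kawamura [KK],
$$2^{(2n-1)k+2n+1}\frac{\langle F,F\rangle}{\langle h,h\rangle}=\Lambda(\kappa,f)\tilde\xi(N)\prod_{i=1}^n\tilde\Lambda(2i+1,f,\mathrm{St})\tilde\xi(2i).$$

**(C)** ([IY]; see [At, §§1–2].) For unitary $\mu$, let $I_m(\mu)$ be the degenerate principal series of the metaplectic group of rank $m$ over $\mathbb Q_p$, induced from $\mu(\det)$ times the $m$-th power of the Weil character. It is irreducible, and its $(\mathbf n(x),\psi(dx))$-coinvariants are $I_{m-1}(\mu\chi_d)\otimes\omega_d$, where $\chi_d=(d,\cdot)$.

If $\chi$ is a Hecke character with $\chi^2=1$ and $\chi_\infty(-1)=(-1)^k$, then $\bigotimes_pI_m(\mu_p\chi_p)$ occurs exactly once in the holomorphic cusp forms of weight $k+m/2$. Call this space $\mathcal A_m(\chi)$. The form $F$ lies in $\mathcal A_N(\chi_{-1}^{N/2})$, whose components are induced from $\mu_p(\det)$.

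**(D)** The bound of Sarnak–Tsimerman [ST] for Kloosterman sums, with exponent $\theta=7/64$, gives
$$\sum_{\ell\le x}\ell^{-1}S(a^2,1;\ell)\ll(x^{1/6}+a^{23/64})(ax)^\varepsilon.$$
For $n\ge2$, Weil's bound can be used instead.

## 3. Fourier–Jacobi coefficients

Let $\eta$ belong to the representation of $\mathrm{Sp}_m(\mathbb Q_p)$ induced from an unramified unitary $\mu(\det)$. On $\mathrm{SL}_2=\mathrm{Sp}\langle e',e\rangle$ it is a function of the bottom row, homogeneous of type $\mu^{-1}|\cdot|^{-(m+1)/2}$. For a Schwartz function $\varphi$ on $V_m(\mathbb Q_p)$, put $\varphi^\flat(x,y)=\int_{U_{m-1}}\varphi(xe'+ye+u)\,du$. Polar coordinates on $V_m/U_m$ give
$$\int\varphi(w)\eta(\mathbf t_w(c))\,dw=\frac{1-p^{-m}}{1-p^{-1}}\operatorname{av}\iint\varphi^\flat(x,y)\,\eta(-cx^2,1-cxy)\,|x|^{m-1}dx\,dy,\tag{3.1}$$
where av averages over simultaneous translates of $\varphi,\eta$ by $\mathrm{GL}_m(\mathbb Z_p)$. Indeed, for $w=xe'+ye+u$ with $u\in U_{m-1}$, the transvection fixes $U_{m-1}$ and sends $e$ to $e-cxw$.

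**Lemma 3.1.** *Let $\eta$ be the normalized spherical vector and $\Phi_j=(\mathbf n(p^{-j})\eta,\eta)$. Put $q=p^{-m}$ and $P(Y)=\prod_\pm(1-\mu(p)^{\pm1}p^{-(m+1)/2}Y)$. Then*
$$\sum_{j\ge0}(\Phi_j-\Phi_{j+1})Y^j=\frac{P(1)}{1+q}\cdot\frac{1+qY}{P(Y)}.$$

*Proof.* Let $A_j$ be (3.1) with $c=p^{-j}$ and $\varphi=1_{V_m(\mathbb Z_p)}$. Separating the primitive vectors gives $A_j=(1-q^2)\Phi_j+q^2A_{j-2}$, with $A_j=1$ for $j\le0$.

Put $z=\mu(p)p^{-(m+1)/2}$. In (3.1) the shell $|x|=p^{-i}$ has mass $(1-q)q^i$. The $y$-integral is $1$ if $i>j$, and $z^{j-i}\int_{\mathbb Z_p}\eta(p^i,y)\,dy$ otherwise. The last integrals have generating series $(1-Y/p)/((1-Y)(1-Y/(pz)))$. Thus
$$\sum_{j\ge0}A_jY^j=\frac q{1-qY}+\frac{(1-q)(1-qY/p)}{(1-qY)P(Y)},$$
and the recursion gives the assertion. ∎

For $\mu=1$ we get $\Phi_j\ll(j+1)p^{-j(m+1)/2}$. Taking absolute values of sections shows that this majorizes the matrix coefficients of every $I_m(\mu)$.

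Let $m\ge2$, and let $H\in\mathcal A_m(\chi)$ be a pure tensor. For almost all $p$, the function $A(c)=(\mathbf n(c)H_p,H_p)$ is $\mathbb Z_p$-periodic, equals $1$ on $\mathbb Z_p$, and is invariant under unit squares (under all units if $m$ is even). Therefore
$$\sum_{j\ge1}\Big|\int_{|c|=p^j}A(c)\psi(-cd)\,dc\Big|\ll\begin{cases}p^{-3/2},&d\in\mathbb Z_p^\times,\\ p^{-1/2},&d\in p\mathbb Z_p.\end{cases}\tag{3.2}$$
In the first case only $j=1$ contributes, through Gauss and Ramanujan sums. The same estimate holds for $A(c)=\int_{V_m(\mathbb Z_p)}(\mathbf t_w(c)H_p,H_p)\,dw$.

For $d\in\mathbb Q_{>0}$, let $H_d$ be the $d$-th Fourier coefficient of $H$ along $\mathbf n$. By (C), on $\mathcal J(\mathbb A)$ it has a finite theta expansion
$$H_d=\sum_iH^i\theta_{\phi_i},\qquad H^i\in\mathcal A_{m-1}(\chi\chi_d),\tag{3.3}$$
with $\phi_i$ Gaussian at $\infty$. Put
$$b_d(H,H')=\int_{[\mathcal J]}H_d\overline{H'_d},\qquad b_{d,v}(H_v,H'_v)=\int(\mathbf n(x)H_v,H'_v)\psi(-dx)\,dx.$$

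**Proposition 3.2.** *For $m\ge2$ we have $b_d=\prod_vb_{d,v}$ on $\mathcal A_m(\chi)$. For pure tensors $H,H'$ and a Schwartz function $\varphi=\bigotimes\varphi_v$,*
$$\int_{[\mathrm{Sp}_m]}H\overline{H'}(\gamma)\sum_{0\ne w\in V_m(\mathbb Q)}\varphi(w\gamma)\,d\gamma=\sum_{d>0}\prod_v\hat A_v(d),\tag{3.4}$$
*where $A_v(c)=\int\varphi_v(w)(\mathbf t_w(c)H_v,H'_v)\,dw$.*

*Proof.* The forms $b_{d,p}$ are nonzero, as one sees from sections supported in the big cell, and their product converges by (3.2). The coinvariants in (C) are irreducible, so $b_d=C_d\prod b_{d,v}$ for a constant $C_d$. By the Iwasawa decomposition this persists when $H,H'$ are translated by the same real element. Unfolding gives (3.4) with $C_d$ inserted, since $\mathrm{Sp}_m$ and $\mathcal J$ have Tamagawa number $1$.

It suffices to show that $C_d$ is independent of $d$. Suppose $C_d=C$. Take $H=H'$, $\varphi_p=1_{V_m(\mathbb Z_p)}$, and $\varphi_\infty\ge0$ of integral $1$ with compact support away from $0$. Replace $\varphi_\infty(w)$ by $\epsilon^{2m}\varphi_\infty(\epsilon w)$ and let $\epsilon\to0$. The left side tends to $(H,H)$. The right side is
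$$C\sum_d\epsilon^2\hat A_\infty(\epsilon^2d)\prod_p\hat A_p(d).$$
By (3.2), the product over $p>p_0$ differs from $1$ by $O(p_0^{-1/2})$ on average over $d\le X$, uniformly in $X$. Hence this Riemann sum tends to $C\prod_vA_v(0)=C(H,H)$, and $C=1$.

Let $m$ be even. Conjugation by $\mathrm{diag}(d1_m,1_m)$ preserves each local representation and is inner at $\infty$. By multiplicity one it preserves $\mathcal A_m(\chi)$ up to a real translation. It carries index $1$ to index $d$, so $C_d=C_1$ by the product formula. This proves the even case.

Let $m$ be odd. For a positive binary matrix $B$, let $b_B$ be the mean square of the $B$-th Fourier–Jacobi coefficient of $H$ over the pointwise stabilizer of the corresponding isotropic plane. For $B=\mathrm{diag}(d,d')$, (3.3) gives
$$b_d(H,H)=\sum_{i,j}(H^i,H^j)(\phi_i,\phi_j),\qquad b_B=\sum_{i,j}b_{d'}(H^i,H^j)(\phi_i|_{Q=0},\phi_j|_{Q=0}).$$
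By the even case, $b_B$ is $C_d$ times the product of the local analogues of the second sum.

Locally, the additive group of binary symmetric matrices acts through the characters with entries $d,\ dQ,\ d'+dQ^2$. So each local sum, divided by $|2d|_v$, is the density at $B$ of the spectral measure of $H_v$. This density is continuous at nonsingular $B$: at $p$ it is invariant under an open subgroup of $\mathrm{GL}_2$, and at $\infty$ it is a Wishart density. The description is symmetric in $d,d'$, and the product is nonzero for suitable $H$. Hence $C_d=C_{d'}$. ∎

Now let $T=\bigotimes T_p$ be a spherical Hecke operator of $\mathrm{SL}_2\subset\mathrm{Sp}_N$. Put $F'=TF$ and
$$R(T)=\frac1{b_1(F,F)}\int_{[\mathrm{Sp}_M]}F'_1\overline{F_1}.$$
Let $\beta_v=b_{1,v}/b_{1,v}(F_v,F_v)$. It is an inner product on the Fourier–Jacobi module, which we write as $\Sigma_v\otimes\omega$. Define
$$\Psi_v(\gamma)=\beta_v(\gamma F'_v,F_v)\qquad(\gamma\in\mathrm{SL}_2(\mathbb Q_v)),$$
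$$G_v(c)=\int_{V_M(\mathbb Q_v)}\beta_v\big(\Sigma_v(\mathbf t_u(c))\otimes\omega(\mathbf v(u/2))\,F'_v,F_v\big)\,du.$$
Put $\nu=\kappa-1/2$. At $\infty$ the integrand is $(1-ic|u|^2/2)^{-\nu}e^{-\pi|u|^2/4}$, so
$$G_\infty(c)=\frac{4^M}{\Gamma(M)}\int_0^\infty(1-2icy/\pi)^{-\nu}e^{-y}y^{M-1}dy.\tag{3.5}$$
This function and its derivatives are $O((1+|c|)^{-M})$, and $\hat G_\infty(d)=0$ for $d\le0$.

Given $\mu_p$ and $T_p$, the functions $\Psi_p$ and $G_p$ make sense for every even $N\ge4$. There is an even integer $D$, depending only on $T$, such that
$$G_p\text{ is }D\mathbb Z_p\text{-periodic};\qquad T_p=1\text{ and }G_p|_{\mathbb Z_p}=1\text{ if }p\nmid D.\tag{3.6}$$
Indeed, $F'_p$ is fixed by $\mathbf v(p^lV_M(\mathbb Z_p))$, where $l\ge0$ depends only on $T_p$ and is $0$ if $T_p=1$. Thus only $u\in p^{-l}V_M(\mathbb Z_p)$ contribute. For such $u$ and $c\in4p^{2l}\mathbb Z_p$, both $\mathbf t_u(c)$ and $1\otimes\omega(\mathbf t_u(c))$ fix the image of $F_p$, and hence so does $\Sigma_p(\mathbf t_u(c))\otimes1$.

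Write $\sum'$ for a sum over $\mathbb Q^\times$ whose terms are grouped by denominator.

**Proposition 3.3.** *We have $R(T)=2\prod_v\Psi_v(1)+\sum'_c\prod_vG_v(c)$.*

*Proof.* Poisson summation gives
$$\theta_\phi(\gamma)\overline{\theta_{\phi'}(\gamma)}=\sum_{u\in V_M(\mathbb Q)}(\omega(\mathbf v(u\gamma/2))\phi,\phi').$$
Insert (3.3) in $R(T)$ and apply (3.4) to the terms $u\ne0$. We obtain
$$R(T)=\prod_v\Psi_v(1)+\sum_{d>0}\prod_v\hat G_v(d).$$
Split $\prod_pG_p$ according to the denominator of $c$. By (3.2) and the rapid decay of $\hat G_\infty$, the resulting double sum converges absolutely. Poisson summation for each denominator turns it into $\prod G_v(0)+\sum'_c\prod G_v(c)$.

Finally, $\int_{V_M(\mathbb A)}\omega(\mathbf v(u/2))\,du$ is the operator $\phi(y)\mapsto\phi(-y)$. It fixes $F_1$, because $F$ is invariant under conjugation by $-1\in\mathrm{SL}_2(\mathbb Z)$. Hence $\prod G_v(0)=\prod\Psi_v(1)$. ∎

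## 4. The local identity

The function $\Psi_p$ is a right $\mathrm{SL}_2(\mathbb Z_p)$-invariant Whittaker function. Put $\Psi_{p,j}=\Psi_p(\mathrm{diag}(p^j,p^{-j}))$, which vanishes for $j<0$. If $T_p=1$, it is proportional to $\Phi_j-\Phi_{j+1}$, so Lemma 3.1 gives
$$\Psi_{p,j}=x^j(w_j+xw_{j-1}),\qquad x=p^{-N/2},\quad w_j=p^{-j/2}\lambda_f(p^j),\quad w_{-1}=0.\tag{4.1}$$
At infinity, $\Psi_\infty(\gamma)=j(\gamma,i)^{-\kappa}\mathbf e(\gamma i-i)$. Define
$$K_v(c)=\int\Psi_v(\mathbf t_{e'+ye}(c))\,dy=\int\Psi_v\begin{pmatrix}1&y\\-c&1-cy\end{pmatrix}\psi(-y)\,dy.$$
These are the usual integrals in the Fourier expansion of a Poincaré series. The Iwasawa decomposition and the substitution $r=1-cy$ give
$$K_p(c)=\begin{cases}\Psi_{p,j}-\Psi_{p,j+1},&|c|=p^j\ge1,\\ \Psi_{p,0}\sum_{r\in(\mathbb Z/p^j)^\times}\psi_p\big((r+r^{-1}-2)/c\big),&|c|=p^{-j}<1,\end{cases}\tag{4.2}$$
$$K_\infty(c)=2\pi i^{-\kappa}|c|^{-1}\mathbf e(-2/c)J_{\kappa-1}(4\pi/|c|).$$
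Put
$$W_v(t)=|t|^{-N/2}K_v(1/t),\qquad W_v^*(t)=\alpha_v(-t)|2|^{-1/2}|t|^{(1-N)/2}\psi_v(t/4)G_v(-1/t).\tag{4.3}$$
Let $\iota$ be the unitary operator by which the Weyl element acts on the completed Kirillov model $L^2(\mathbb Q_p^\times)$ of $\tau_p$.

**Proposition 4.1.** *For every even $N\ge4$ we have $\iota W_p=W_p^*$.*

*Proof.* For a Schwartz function $\varphi$ on $V_N(\mathbb Q_p)$, put
$$\hat\varphi(w)=\int\varphi(w_1)\psi(\{w_1,w\})\,dw_1,\qquad A_\varphi(c)=\int\varphi(w)\beta_p(\mathbf t_w(c)F'_p,F_p)\,dw.$$
We first show that
$$\iota:\ |t|^{-N/2}A_\varphi(1/t)\longmapsto|t|^{-N/2}A_{\hat\varphi}(-1/t).\tag{4.4}$$
The vectors $\int\varphi(w)\mathbf t_w(c)F'_p\,dw$, and those for $\hat\varphi$, are fixed by one open subgroup. They therefore lie in a finite-dimensional space. So we may replace $\beta_p(\cdot,F_p)$ by evaluation at a point and, after translation, use (3.1).

With $c=1/t$ and $y=rx+t/x$, the double integral in (3.1) becomes $|t|^{N/2}\int\eta(1,r)W_{\phi_r}(t)\,dr$, where
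$$\phi_r(x,y)=\varphi^\flat(x,y+rx),\qquad W_\phi(t)=|t|^{1/2}\int\phi(x,t/x)\mu_p(t/x^2)\frac{dx}{|x|}.$$
The $r$-integral converges in $L^2$, since $\eta(1,r)\ll(1+|r|)^{-5/2}$ and $W_{\phi_r}(t)\ll|t|^{1/2}\log^+(C(1+|r|)/|t|)$. The functions $W_\phi$ form the standard model of $\tau_p$ from the Weil representation, in which $\iota W_\phi(t)=W_{\hat\phi}(-t)$ [JL, §3]. The map $\varphi\mapsto\phi_r$ commutes with the symplectic Fourier transform. This proves (4.4).

Take $l$ as in the proof of (3.6). For $i,j\ge1$, let $\varphi$ be $p^{j+2Ml}$ times the characteristic function of
$$(1+p^j\mathbb Z_p)e'+p^{-i}\mathbb Z_pe+p^lV_M(\mathbb Z_p).$$
Conjugation by $\mathbf v(p^lV_M(\mathbb Z_p))$ removes the last component. Thus $A_\varphi(c)$ is the average, over $r\in1+p^j\mathbb Z_p$, of the integral defining $K_p(r^2c)$ truncated to $|y|\le p^i$. It equals $K_p(c)$ for $|c|\ge1$. For $|c|<1$ it is $O(|c|^{-1})$ and tends to $K_p(c)$. Hence the left function in (4.4) tends to $W_p$ in $L^2$.

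Letting first $i$ and then $j$ tend to infinity, $A_{\hat\varphi}(c)$ tends to
$$\int_{p^{-l}V_M(\mathbb Z_p)}\int\beta_p(\mathbf t_{xe+u}(c)F'_p,F_p)\psi(x)\,dx\,du,$$
where the inner integral is taken over large balls. Conjugate $u$ into $U_M$ by $\mathrm{Sp}_M(\mathbb Z_p)$. Then $\mathbf t_{xe+u}(c)=\mathbf n(cx^2)\mathbf v(cxu)\mathbf t_u(c)$ acts as $\Sigma_p(\mathbf t_u(c))\otimes\psi(c(x+Q)^2)$, and
$$\int\psi(c(x+Q)^2+x)\,dx=\alpha_p(c)|2c|^{-1/2}\psi(-1/(4c))\,\psi(-Q).$$
Since $\psi(-Q)=\omega(\mathbf v(-u/2))$, the right function in (4.4) tends pointwise to $W_p^*$. ∎

The real counterpart is a change of variable. Let $\mathcal C$ be the upper semicircle from $-4$ to $0$, and put
$$\rho(z)=i^{-\kappa}2^{2-\kappa}\pi^\nu\Gamma(\nu)^{-1}(-z(z+4))^{\nu-1}.$$

**Lemma 4.2.** *For $t>0$,*
$$W_\infty(t)=t^k\int_{\mathcal C}\mathbf e(tz)\rho(z)\,dz,\qquad W^*_\infty(t)=t^k\int_{\mathcal C}z^{-2k}\mathbf e(-t/z)\rho(z)\,dz.$$
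*The values at $-t$ are the complex conjugates.*

*Proof.* The first formula is Poisson's integral for $J_{\kappa-1}$. In the second, substitute $-1/z=1/4+ix/(2\pi t)$. The right side becomes
$$\frac{e^{-\pi i/4}}{\sqrt2}\,t^{-M/2}\mathbf e(t/4)\cdot\frac{4^M}{\Gamma(\nu)}\int_0^\infty\Big(1+\frac{2ix}{\pi t}\Big)^{-M}e^{-x}x^{\nu-1}dx.$$
The second factor equals $G_\infty(-1/t)$, since by (3.5) both are
$$\frac{4^M}{\Gamma(\nu)\Gamma(M)}\int_0^\infty\!\!\int_0^\infty e^{-x-y-2ixy/(\pi t)}x^{\nu-1}y^{M-1}dx\,dy.$$
The last assertion follows from (4.3). ∎

## 5. Computation of the period

For $a\ge1$ put $\Psi(a)=\prod_p\Psi_{p,\mathrm{ord}_pa}$.

**Proposition 5.1.** *We have*
$$\sum_c{}'\prod_vG_v(c)=4\pi i^{-\kappa}\sum_{a\ge1}a\Psi(a)\sum_{\ell\ge1}\frac{S(a^2,1;\ell)}{\ell}J_{\kappa-1}\Big(\frac{4\pi a}\ell\Big).$$

*Proof.* The identity expresses the modularity of $f$. To justify the summations we introduce a parameter $s$ with $\sigma=\operatorname{Re}s\ge N/2$.

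*Deformation.* Put $x=p^{-s}$ in (4.1) and apply $T_p$ to obtain $\Psi_p^s$. Define $K_p^s$ by (4.2). Define $W_p^s$ and $G_p^s$ by (4.3), with $2s$ in place of $N$ and $\iota W_p^s$ in place of $W_p^*$.

Let $W_p^\circ$ be the spherical Kirillov function, so that $W_p^\circ(p^j)=w_j$. For $T_p=1$ and $j\ge0$,
$$W_p^s(p^j)=w_j+x(w_{j-1}-w_{j+1})-x^2w_j.$$
On $|t|=p^j>1$, the function $W_p^s$ is $x^j$ times the sum in (4.2). Moreover, $1_{\mathbb Z_p^\times}$ is a combination of three translates of $W_p^\circ$. A general $T_p$ only combines finitely many shifts of the sequence (4.1) and changes finitely many terms.

It follows that $W_p^s$ is a Laurent series in $x$ with finite principal part. Its $j$-th coefficient is a combination of translates of $W_p^\circ$ by matrices of height $p^{O(|j|+1)}$, with coefficients of total size $p^{O(|j|+1)}$. By Weil's bound it converges in $L^2$ for $0<|x|<p^{-1/2}$. For $p\nmid D$ it is a power series with constant term $W_p^\circ$, and
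$$\|\iota W_p^s-W_p^\circ\|=\|W_p^s-W_p^\circ\|\ll p^{-3/2}.\tag{5.1}$$

By Proposition 4.1, $G_p^s$ satisfies (3.6) for $s=2,3,\dots$. The corresponding values of $x$ accumulate at $0$, so $G_p^s$ satisfies (3.6) for all $s$.

*The identity for large $\sigma$.* For a smooth Kirillov vector $W$ of $\bigotimes_p\tau_p$, the cusp form $f_W(z)=\sum_{t>0}W(t)t^k\mathbf e(tz)$ satisfies $f_W(z)=z^{-2k}f_{\iota W}(-1/z)$. Integrate against $\rho$, and treat $t<0$ in the same way with antiholomorphic forms. Lemma 4.2 gives
$$\sum_{t\in\mathbb Q^\times}W(t)W_\infty(t)=\sum_{t\in\mathbb Q^\times}(\iota W)(t)W^*_\infty(t).$$
Termwise integration is allowed, because the expressions in that lemma are $O(\min(1,t^{-3/2}))$ even with absolute values inside.

Apply this to each coefficient of the Dirichlet series $\prod_pW_p^s$. By the description in terms of translates, the absolute sums on both sides grow polynomially with the index. For large $\sigma$ we may add the identities, and the product formulas give
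$$\sum_{c\ne0}|c|^{N/2-s}K_\infty(c)\prod_pK_p^s(c)=\sum_{c\ne0}|c|^{N/2-s}G_\infty(c)\prod_pG_p^s(c).\tag{5.2}$$
It remains to group each side so that it converges locally uniformly on $\sigma\ge N/2$.

*The left side.* Write $c=\pm\ell/a$ in lowest terms. Then $S(a,a;\ell)=S(a^2,1;\ell)$. Also, $S(r^2a^2,1;r\ell)$ is $S(a^2,1;\ell)$ times the Möbius function of $r$ if $(r,\ell)=1$, and is $0$ otherwise. By (4.2) the left side is therefore
$$4\pi i^{-\kappa}\sum_{a\ge1}a^{1+s-N/2}\Psi^s(a)\sum_{\ell\ge1}\frac{S(a^2,1;\ell)}{\ell^{1+s-N/2}}J_{\kappa-1}\Big(\frac{4\pi a}\ell\Big).$$
The outer coefficient is $O(a^{(1-N)/2+\varepsilon})$ by (4.1). The inner sum is $O(a^{13/32+\varepsilon})$. To see this, use Weil's bound for $\ell\le a^{29/32}$, and (D) with partial summation for larger $\ell$, noting that $J_{\kappa-1}(y)\ll y^{-1/2}$ and $yJ'_{\kappa-1}(y)\ll\min(y^{1/2},y^{\kappa-1})$. Since $N\ge4$, the series converges as required.

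*The right side.* Let $E_a$ be the supremum of the absolute value of the Fourier transform of the part of $\prod_pG_p^s$ with denominator $a$. It is a product of local factors $E_{p,j}$, with $j=\mathrm{ord}_pa$. For $j\ge1$, (4.3) gives
$$p^{j(\sigma-2)}E_{p,j}\ll p^{-j/2}\|\iota W_p^s\|_{L^2(p^j\mathbb Z_p^\times)}.$$
This is $O(p^{-j/2})$ for $p\mid D$. For $p\nmid D$ it is $O(jp^{-j}+p^{-(j+3)/2})$ by (5.1), and $E_{p,0}=1$.

When $p\nmid D$ and $j=1$, the contribution of $W_p^\circ$ gains a further factor $p^{-1/2}$. This is a Gauss sum, because $\alpha_p(c)$ is a multiple of the Legendre symbol on $|c|=p$. Thus $p^{\sigma-2}E_{p,1}\ll p^{-3/2}$, and $\sum_aE_aa^{\sigma-7/4}$ has a locally uniform convergent majorant.

By (3.6) and completion of sums, the sum of $\prod_pG_p^s(c)$ over the $c$ of denominator $a$ in an interval of length at most $1$ is $O(E_a\log2a)$. Partial summation over $|c|\ge1/a$, using (3.5), bounds their total contribution to (5.2) by $O(E_aa^{\sigma-2}\log^22a)$. This is summable, so (5.2) continues to $s=N/2$. ∎

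*Proof of Theorem 1.1.* Propositions 3.3 and 5.1 and Petersson's formula give
$$R(T)=\frac{2\Gamma(\kappa-1)}{(4\pi)^{\kappa-1}}\sum_g\frac{\mathcal D_T(g)}{\langle g,g\rangle},\qquad \mathcal D_T(g)=\sum_{a\ge1}a\Psi(a)\lambda_g(a^2).\tag{5.3}$$
The series $\mathcal D_T(g)$ is the inner product of $\prod_p\Psi_p$ with the Whittaker function of $g$ on $\mathbf n(\mathbb A_{\rm fin})\backslash\mathrm{SL}_2(\mathbb A_{\rm fin})$. Hence $\mathcal D_T(g)=T(g)\mathcal D_1(g)$, where $T(g)$ is the eigenvalue of $T$ on $g$.

Put $X=p^{-M/2}$, $\alpha=\mu_p(p)$ and $\Delta(Y)=1-(\lambda_g(p)^2-2)Y+Y^2$. Then $\sum_j\lambda_g(p^{2j})Y^j=(1+Y)/\Delta(Y)$. By (4.1), the Euler factor of $\mathcal D_1(g)$ is
$$\sum_{j\ge0}X^j\big(\lambda_f(p^j)+X\lambda_f(p^{j-1})\big)\lambda_g(p^{2j})=\frac{(1-X^2)(1+\alpha X)(1+\alpha^{-1}X)}{\Delta(\alpha X)\Delta(\alpha^{-1}X)}.$$
Therefore
$$\mathcal D_1(g)=\frac{L(k+n,\mathrm{St}(g)\otimes f)}{L(M,f,\mathrm{St})}.\tag{5.4}$$

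On the other hand, $F$ restricts to $\sum_g\langle g,g\rangle^{-1}\mathcal F_{h,g}\otimes g$. Let $\mathrm{vol}_m$ be the volume stated in Section 2. By (A) and Lemma 3.1,
$$b_1(F,F)R(T)=\frac{e^{-4\pi}}{\mathrm{vol}_M}\sum_gT(g)\frac{\langle\mathcal F_{h,g},\mathcal F_{h,g}\rangle}{\langle g,g\rangle^2},$$
$$b_1(F,F)=\prod_vb_{1,v}(F_v,F_v)=\frac{\langle F,F\rangle}{\mathrm{vol}_N}\cdot\frac{(4\pi)^\kappa e^{-4\pi}}{\Gamma(\kappa)}\cdot\frac{\zeta(2N)}{\zeta(N)L(\kappa,f)}.$$
The characters $T\mapsto T(g)$ are distinct by (A), so we may compare their coefficients in (5.3). This gives
$$\begin{aligned}\frac{\langle\mathcal F_{h,g},\mathcal F_{h,g}\rangle}{\langle g,g\rangle\langle F,F\rangle}&=\frac{8\pi^{N+1}}{(\kappa-1)\Gamma(N)\zeta(N)}\cdot\frac{L(k+n,\mathrm{St}(g)\otimes f)}{L(\kappa,f)L(M,f,\mathrm{St})}\\&=2^{1-2n}\frac{\Lambda(k+n,\mathrm{St}(g)\otimes f)}{\tilde\xi(N)\Lambda(\kappa,f)\tilde\Lambda(M,f,\mathrm{St})}.\end{aligned}$$
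The Euler products converge absolutely, so $\mathcal F_{h,g}\ne0$. Substituting (B) gives $C_{h,g}=2^{(2n-1)k+4n}$. ∎

## 6. Examples

Theorem 1.1 shows in particular that $C_{h,g}\in\mathbb Q(f)\mathbb Q(g)$ for all $k>n$. For $n=1$ it reads $C_{h,g}=2^{k+4}$. Thus the lift of weight $12$ and degree $3$ has $C_{h,g}=2^{14}$, and both lifts of weight $16$ have $C_{h,g}=2^{18}$. These are the values computed in [IKK, §6].
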